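\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{parskip}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\E{\mathbb E}
\newcommand\Zh{\widehat{\mathbb Z}}
\newcommand\OK{\mathcal O_K}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\T{\mathcal T}
\newcommand\lsim{\lessapprox}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\fc{\mathfrak c}
\newcommand\fp{\mathfrak p}
\newcommand\fK{\mathfrak K}
\newcommand\fS{\mathfrak S}
\DeclareMathOperator\Nm{Nm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The Furstenberg--S\'ark\"ozy exponent for norm forms]{The Furstenberg--S\'ark\"ozy exponent for norm forms and the parity of the degree}
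\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 11D57, 11P55, 11R42}
\keywords{S\'ark\"ozy's theorem, norm forms, reflection positivity, circle method}

\begin{abstract}
Let $D_K(N)$ be the largest size of a set $A\subset[N]$ in which no two distinct elements differ by the norm of an algebraic integer of the number field $K$. We prove that $D_K(N)\ll N^{1-1/n+\eps}$ for every $K$ of odd degree $n\ge21$, with no condition on its Galois group or ramification. When $K$ has an inert prime, as it always does if $n$ is prime, this determines the exponent: $D_K(N)=N^{1-1/n+o(1)}$. The parity condition cannot be dropped. For every $\delta>0$ there are fields of arbitrarily large even degree $n$, with an inert prime, for which $D_K(N)\gg N^{1-\delta/n}$.
\end{abstract}
\maketitle

\section{Introduction}

Furstenberg \cite{Fur} and S\'ark\"ozy \cite{Sar} showed that the largest size $D(N)$ of a subset of $[N]$ without nonzero square differences is $o(N)$. Green and Sawhney \cite{GS} proved that $D(N)\ll N\exp(-c\sqrt{\log N})$, and a recent preprint of OpenAI \cite{OAI} obtains $D(N)\ll N^{1-c}$ for an extremely small $c>0$. In the other direction, Ruzsa \cite{Ruz} constructed sets of size $\gg N^{0.733}$, and Krachun \cite{Kra} raised the exponent to $0.7527$. Ruzsa also asked whether
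\[
\lim_{N\to\infty}\frac{\log D(N)}{\log N}
\]
exists. Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} pose the same question for cubes, where the lower and upper exponents they record are $0.8616\ldots$ and $59/60$. For the norm form $x^2+y^2$ there is a similar gap, between the exponent $1/2$ of Younis \cite{You} and the exponent $7/8$ of Fan and Lott \cite{FL}.

We answer Ruzsa's question for a large class of norm forms of higher degree. Let $K$ be a number field of degree $n$, let
\[
\mathcal N_K=\{|\Nm\alpha|:\ \alpha\in\OK,\ \alpha\ne0\},
\]
and let $D_K(N)$ be the largest size of a set $A\subset[N]$ with $(A-A)\cap\mathcal N_K=\emptyset$. Since $n$-th powers are norms, the preprint \cite{OAIpoly} gives some power saving for $D_K(N)$, again a minute one. Our aim is the correct exponent. We work under the local condition
\begin{equation}\label{eq:sym}
\text{above every rational prime $p$ there is a prime $\fp$ with $-1\in\Nm_{K_\fp/\Q_p}(K_\fp^\times)$.}
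\end{equation}
Every field of odd degree satisfies \eqref{eq:sym}: one of the local degrees above $p$ is odd, and there $-1$ is the norm of $-1$.

\begin{thm}\label{thm:main}
Let $K$ be a number field of degree $n\ge21$. Suppose that $n$ is odd, or more generally that \eqref{eq:sym} holds. Then
\[
D_K(N)\ll_{K,\eps}N^{1-1/n+\eps}\quad\text{for every }\eps>0.
\]
If in addition some rational prime is inert in $K$, then
\[
\lim_{N\to\infty}\frac{\log D_K(N)}{\log N}=1-\frac1n.
\]
\end{thm}

By Chebotarev's theorem, an inert prime exists exactly when the Galois group of the normal closure contains an $n$-cycle. So the limit is determined for every field of prime degree at least $23$, and for every field of odd degree $n\ge21$ whose group is $C_n$, $A_n$ or $S_n$. For fields without an inert prime we obtain only the upper bound.

The number $21$ comes from subconvexity. Call $\kappa\in(0,1/4]$ \emph{admissible} if
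\begin{equation}\label{eq:subconvex}
L(\tfrac12+it,\Psi)\ll_{K,\delta}\bigl(\Nm\mathfrak q\,(1+|t|)^n\bigr)^{1/4-\kappa+\delta}
\end{equation}
for all $\delta>0$, all real $t$ and all narrow ray class characters $\Psi$ of $K$ to any modulus $\mathfrak q$. Our proof works whenever $n\ge1/\kappa$. Wu \cite{Wu} proves \eqref{eq:subconvex} with $\kappa=(1-2\theta)/16$, where $\theta$ is any exponent towards the Ramanujan conjecture for $\mathrm{GL}_2$ over $K$. Blomer and Brumley \cite{BB} give $\theta=7/64$, so $\kappa=25/512>1/21$ is admissible. The Lindel\"of hypothesis would allow all $n\ge4$. Quadratic and cubic fields are beyond the method.

The lower bound in Theorem \ref{thm:main} is Ruzsa's digit construction, which was adapted to forms in \cite{You}. If $p$ is inert, then the $p$-adic valuation of a norm is a multiple of $n$. Take the integers in $[0,p^{nj})$ whose base-$p$ digits vanish in positions $0,n,2n,\dots$. There are $p^{(n-1)j}$ of them, and none of their nonzero differences has valuation divisible by $n$. Hence
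\[
D_K(N)\gg N^{1-1/n}.
\]
Theorem \ref{thm:main} says that in odd degree nothing does substantially better. In even degree the ramified primes can cooperate to do much better.

\begin{thm}\label{thm:even}
For every $\delta>0$ there are number fields $K$ of arbitrarily large even degree $n$, each having an inert prime, such that $D_K(N)\gg_K N^{1-\delta/n}$.
\end{thm}

We now outline the proof of the upper bound. Put $X=N^{1/n}$. Norms are closed under multiplication by $m^n$. So an extremal counterexample $A$ has density at least $X^{-1+\eps}$, and its density in a class modulo $m^n$ is larger by a factor of at most $2m^{1-\eps}$. We deduce that the normalized Fourier mass of $A$ at the rationals of denominator up to $Q$ is at most $N^{o(1)}Q^{1-\eps}$ (Lemma \ref{lem:restriction}). We then construct a weight on norms whose major arc coefficients are essentially those of the primes, with errors $N^{1+o(1)}/X$. This shows that a Fourier lift $f$ of $A$ to $\Zh=\prod_p\Z_p$ has almost no pairs whose difference is a suitable unit multiple of a small integer (Corollary \ref{cor:vanish}).

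These major arc coefficients change sign. We recover positivity by counting configurations indexed by a cube $\{0,1\}^r$, in which the points that agree modulo a large prime must form a subcube. This count is a power of a seminorm, so it is bounded below. After passing to a suitable progression, almost all of it comes from configurations in which distant vertices are incongruent modulo every large prime.

The ramified primes remain, and parity enters there. By \eqref{eq:sym}, ``$x-y$ is a local norm'' is a symmetric relation. At most $n$ dilates of it partition all pairs. Lov\'asz's theta function \cite{Lov} converts this into a positive definite kernel with just the decay $1/n$ that we need (Lemma \ref{lem:ramified}).

Several ideas are borrowed. From \cite{OAI} we take the plan of applying a reflection positive seminorm to a signed Fourier lift, and of removing an exceptional part of the measure by inclusion--exclusion. The underlying inequality goes back to \cite{FILS} and \cite{Gow}. Our measure is different, and comparing the seminorm with its own restrictions keeps the size of the cube out of the final exponent. Lemma \ref{lem:restriction} plays the role of the level-$d$ inequality of \cite{GS}. Truncated expansions of local weights are used as in \cite{Green,FLMMR}, and the extension of a kernel through the powers of a prime follows Matolcsi and Ruzsa \cite{MR}.

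\subsection*{Notation and conventions}
Until Section \ref{sec:even} we fix $K$ satisfying \eqref{eq:sym}, an admissible $\kappa$ with $n\kappa\ge1$ (so $n\ge4$), and $0<\eps<1/2$. Implied constants may depend on these. We let $S$ be the set of rational primes that ramify in $K$, take $N$ large, and put $X=N^{1/n}$. We write $Y\lsim Y'$ if $|Y|\ll_\delta N^\delta Y'$ for every $\delta>0$.

Put $e(\theta)=e^{2\pi i\theta}$, and let $q(\xi)$ be the denominator of $\xi\in\Q/\Z$. A \emph{polynomial} is a finite sum $h(x)=\sum_\xi\widehat h(\xi)e(\xi x)$ on $\Zh$. It has \emph{level} $Q$ if it involves only frequencies with $q(\xi)\le Q$. Its part with $q(\xi)=q$ is $h_q$, and $h_{\le T}$, $h_{>T}$ are defined likewise. For $m\in\N$ and $a\in\Zh$ we set
\[
h^{m,a}(x)=h(a+m^nx),\qquad \|h\|_2^2=\sum_\xi|\widehat h(\xi)|^2,\qquad \|h\|_*^2=\sum_\xi\frac{|\widehat h(\xi)|^2}{q(\xi)}.
\]
For a finitely supported function $g$ on $\Z$, we write $\widehat g(\theta)=\sum_xg(x)e(-\theta x)$ and $g_{d,a}(y)=d\,g(a+dy)$. The large sieve \cite[Chapter 7]{IK} states that if $h$ has level $Q$, then the sum of $|h|^2$ over $Y$ consecutive integers is at most $(Y+Q^2)\|h\|_2^2$.

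\section{The key global and local estimates}

Call a probability measure $g$ on $[N]$ \emph{spread} if
\begin{equation}\label{eq:spread}
g\le\frac{X^{1-\eps}}N,\qquad\text{and}\qquad\sum_yg_{d,a}(y)\le2m^{1-\eps}\quad\text{whenever }d\mid m^n,\ d\le N,\ a\in\Z.
\end{equation}
Our first lemma improves the large sieve for such measures.

\begin{lem}\label{lem:restriction}
Let $g$ be spread, let $d\mid m^n$, and let $Q\ge1$ satisfy $dQ^2\le N$. If $|\gamma|\le g_{d,a}$ pointwise, then
\[
\sum_{q(\xi)\le Q}|\widehat\gamma(\xi)|^2\lsim m^{2-2\eps}Q^{1-\eps}.
\]
\end{lem}

\begin{proof}
For $1\le Q\le\sqrt N$, let $B(m,Q)$ be the least constant such that
\begin{equation}\label{eq:B}
\sum_yg_{d,a}(y)|h(y)|^2\le B(m,Q)\,(mQ)^{1-\eps}\|h\|_2^2
\end{equation}
for all $d\mid m^n$ with $dQ^2\le N$, all $a$, and all $h$ of level $Q$. Trivially $B(m,Q)\le2Q^2$, so $B=\sup B(m,Q)$ is finite. It suffices to show that $B\lsim1$. Indeed, for $h(y)=\sum_{q(\xi)\le Q}\widehat\gamma(\xi)e(\xi y)$ we have $\|h\|_2^4=|\sum\gamma\overline h|^2\le2m^{1-\eps}\sum g_{d,a}|h|^2$.

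If $mQ\ge X$, the large sieve and the first condition in \eqref{eq:spread} give $B(m,Q)\le3$. Suppose that $mQ<X$, so that $dQ^4\le(mQ)^n\le N$. Fix $\delta>0$ and put $G=N^\delta$. By M\"obius inversion,
\begin{equation}\label{eq:gcd}
|h|^2=h'+\sum_{k>G}b_k|h^{(k)}|^2,\qquad\text{where}\quad h'=\sum_{(q,q')\le G}h_q\overline{h_{q'}},\quad h^{(k)}=\sum_{k\mid q}h_q,
\end{equation}
and $|b_k|$ is at most the number of divisors of $k$.

Suppose that $\xi$ is a difference of fractions with denominators $q,q'$, where $(q,q')=j\le G$. Then $qq'\mid j^2q(\xi)$, and given $\xi,q,q'$ there are at most $j$ such pairs of fractions. So $\xi$ has $\lsim G^2$ representations, and $\|h'\|_2\lsim G\|h\|_2^2$. As $h'$ has level $Q^2$, Cauchy--Schwarz and \eqref{eq:B} give
\[
\sum_yg_{d,a}(y)|h'(y)|\le\bigl(2m^{1-\eps}\cdot B\,(mQ^2)^{1-\eps}\bigr)^{1/2}\|h'\|_2\lsim GB^{1/2}(mQ)^{1-\eps}\|h\|_2^2.
\]
For the other terms of \eqref{eq:gcd}, split $y$ into classes $b$ modulo $k$. The polynomial $h^{(k)}(b+k\,\cdot)$ has level $Q/k$, and its squared norm has mean $\|h^{(k)}\|_2^2$ over $b$. Since $dk\mid(mk)^n$,
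\[
\sum_yg_{d,a}(y)|h^{(k)}(y)|^2\le B(mk,Q/k)\,(mQ)^{1-\eps}\|h^{(k)}\|_2^2.
\]
The divisor bound gives $\sum_k|b_k|\,\|h^{(k)}\|_2^2\lsim\|h\|_2^2$. Therefore
\[
B(m,Q)\lsim GB^{1/2}+\max_{G<k\le Q}B(mk,Q/k).
\]
After at most $1/\delta$ iterations the maximum is empty. Thus $B\lsim GB^{1/2}+1$, so $B\lsim N^{2\delta}$. As $\delta$ was arbitrary, the lemma follows.
\end{proof}

The \emph{lift} of $g$ is the real polynomial $f(x)=\sum_{q(\xi)\le X}\widehat g(\xi)e(\xi x)$, which has mean $1$.

\begin{cor}\label{cor:lift}
If $g$ is spread, then uniformly in $m\in\N$, $a\in\Zh$ and $T\ge1$,
\[
\|f^{m,a}\|_*\lsim m^{1-\eps}\qquad\text{and}\qquad\|(f_{>T})^{m,a}\|_*\lsim m^nT^{-\eps/2}.
\]
\end{cor}

\begin{proof}
Multiplication by $m^n$ on $\Q/\Z$ is $m^n$-to-one and divides denominators by at most $m^n$. Hence $\|h^{m,a}\|_*\le m^n\|h\|_*$ for every $h$, and the second bound follows from Lemma \ref{lem:restriction} by dyadic summation.

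For the first bound we may take $a\in\Z$. We may also take $m\le N$, since $|f|\le X^2\le N^{1-\eps}$. Group the terms $f_q$ according to $d=(q,m^n)$; there are $\lsim1$ groups. If $q=ds$, then all frequencies of $(f_q)^{m,a}$ have denominator $s$. Moreover,
\[
f_q(x)=\sum_{q'\mid q}\mu(q/q')\,q'\sum_{y\equiv x\ (q')}g(y).
\]
Put $d'=(q',d)$, so that $q'/d'$ divides $s$. On the class $a+m^n\Zh$, the term indexed by $q'$ has mean square at most $\sum_{q(\xi)\mid q'/d'}|\widehat{g_{d',a}}(\xi)|^2$. So the group indexed by $d$ has squared $*$-norm
\[
\lsim\sum_{d'\mid d}\ \sum_{s\le X/d}\frac1s\sum_{q(\xi)\mid s}|\widehat{g_{d',a}}(\xi)|^2\lsim\sum_{d'\mid d}\ \sum_{q(\xi)\le X/d}\frac{|\widehat{g_{d',a}}(\xi)|^2}{q(\xi)}\lsim m^{2-2\eps},
\]
by Lemma \ref{lem:restriction}.
\end{proof}

We turn to exponential sums over norms. Let $H=\prod_p\Nm\bigl((\OK\otimes\Z_p)^\times\bigr)$. This is an open subgroup of $\Zh^\times$. Its factor at each $p\notin S$ is $\Z_p^\times$, and it contains $-1$ by \eqref{eq:sym}. Fix a narrow ideal class $\fK$. There is a unique coset $U=U_\fK$ of $H$ whose projection $U_S$ to $\prod_{p\in S}\Z_p^\times$ contains the norms of all ideals of $\fK$ prime to $S$.

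Let $Z\in\Zh$ be random, with the following independent parts. The part at $S$ is uniform on $U_S$. For $p\notin S$, the coordinate $Z_p$ is the norm of a uniform element of $\OK\otimes\Z_p$. Put
\[
\rho(\xi)=\E\,e(\xi Z),\qquad\fS(d)=\sum_{q(\xi)\le X}\rho(\xi)e(\xi d).
\]
Since $-1\in H$, the function $\rho$ is real and even. If $\Phi$ is any function of the valuations of $Z$ with $|\Phi|\le1$, then
\begin{equation}\label{eq:rho}
\E\,\Phi\,e(\xi Z)\ll_\delta q(\xi)^{-1+\delta}.
\end{equation}
To see this, note first that the left side vanishes unless the $S$-part of $q(\xi)$ is bounded. Now let $p\notin S$ and $p^j\,\|\,q(\xi)$. Given its valuation $i$, the coordinate $Z_p$ is $p^i$ times a uniform unit, so it contributes a normalized Ramanujan sum of size at most $2p^{\min(i,j)-j}$. The valuation equals $i$ with probability at most $(i+1)^np^{-i}$. The local factor is therefore $O((j+1)^{n+1}p^{-j})$, which gives \eqref{eq:rho}.

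Let $r_\fK(k)$ count the ideals of norm $k$ in $\fK$ that are prime to $S$. Its mean value is
\[
\varrho=\frac1{h^+}\operatorname*{Res}_{s=1}\zeta_K(s)\prod_{p\in S}\prod_{\fp\mid p}\Bigl(1-\frac1{\Nm\fp}\Bigr),
\]
where $h^+$ is the narrow class number. Put $L=X^2$, and let $\mathcal L$ be the set of primes in $(L,2L]$ that are norms of totally positive elements of $\OK$. By the prime ideal theorem for ideal classes, $|\mathcal L|\gg L/\log L$. For $d\ge1$ define
\[
\nu_0(d)=\frac1{\varrho|\mathcal L|}\sum_{\ell\in\mathcal L,\ \ell\mid d}\ell\,r_\fK(d/\ell).
\]
This weight is supported on norms of ideals in $\fK$.

\begin{lem}\label{lem:arcs}
Fix a smooth function $\eta$ supported in $[1/2,2]$. Uniformly for $2N/X\le Y\le2N$ and $\theta\in\R$,
\[
\sum_d\eta(d/Y)\bigl(\nu_0(d)-\fS(d)\bigr)e(\theta d)\lsim N/X.
\]
\end{lem}

\begin{proof}
By Dirichlet's theorem, $\theta=a/q+\beta$ with $(a,q)=1$, $q\le Y/L$ and $|\beta|\le L/(qY)$. Put $I(\beta)=\int\eta(u/Y)e(\beta u)\,du$. We show that the sums involving $\fS$ and $\nu_0$ both equal $\rho(a/q)I(\beta)$ up to an error $\lsim N/X$. By \eqref{eq:rho}, this main term is itself $\lsim N/X$ when $q>X$.

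Since $Y\ge2X^3$, every fraction other than $a/q$ with denominator at most $X$ lies at distance at least $1/(2qX)\ge X/(2Y)$ from $\theta$. Poisson summation now gives the claim for $\fS$.

For $\nu_0$, suppose first that $q>L$. We separate the variables in $\eta(\ell k/Y)$ by Mellin inversion and apply Vinogradov's bilinear estimate \cite[Chapter 13]{IK},
\[
\sum_{\ell\le2L}\ \sum_{k\le2Y/L}a_\ell b_k\,e(\theta\ell k)\lsim\|a\|_{\ell^2}\|b\|_{\ell^2}\bigl(Y/q+L+Y/L+q\bigr)^{1/2}.
\]
Our coefficients are $\lsim1$, so the sum is $\lsim Y^{1/2}(Y/L+L)^{1/2}\ll N/X$.

Now let $q\le L$. Fix $q_0$, whose prime factors are the primes of $S$, such that $H$ contains every unit congruent to $1$ modulo $q_0$. Put $q_1=q_0q$. Factor each ideal prime to $S$ as $\fb\fc$, where all primes of $\fb$ divide $q$ and $\fc$ is prime to $q_1$. For fixed $\fb$, Fourier expansion on the product of the narrow class group and $(\Z/q_1\Z)^\times$ gives
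\begin{equation}\label{eq:characters}
\one_{\fb\fc\in\fK}\;e\Bigl(\frac{a\ell\Nm(\fb\fc)}q\Bigr)=\sum_{\psi,\chi}c_\fb(\psi,\chi)\,\chi(\ell)\,\psi(\fc)\chi(\Nm\fc),\qquad\sum_{\psi,\chi}|c_\fb(\psi,\chi)|^2\le1.
\end{equation}
Put $V(s)=\int\eta(u)e(\beta Yu)u^{s-1}du$ and $P(s,\chi)=|\mathcal L|^{-1}\sum_{\ell\in\mathcal L}\chi(\ell)\ell^{1-s}$. Our sum is
\[
\frac1\varrho\sum_\fb\sum_{\psi,\chi}\frac{c_\fb(\psi,\chi)}{2\pi i}\int_{(2)}\Bigl(\frac Y{\Nm\fb}\Bigr)^sV(s)P(s,\chi)L\bigl(s,\psi\cdot(\chi\circ\Nm)\bigr)\,ds,
\]
where the ray class characters are taken modulo $q_1\OK$. We move the contour to $\Re s=1/2$.

A pole occurs only when $\psi\cdot(\chi\circ\Nm)$ is trivial. In that case $\chi=1$ on $\mathcal L$, so $P(1,\chi)=1$. The sum of $c_\fb(\psi,\chi)$ over these pairs is the mean of the left side of \eqref{eq:characters}, with $\ell=1$, as $\fc$ runs over the ray classes. On the ray classes with $\fb\fc\in\fK$, the norm of $\fc$ is equidistributed in a coset of $H$ modulo $q_1$. So this mean is $1/h^+$ times the expectation of $e(aZ/q)$, conditioned on the elements defining $Z$ generating $\fb$ at the primes $p\mid q$, $p\notin S$. That event has probability $(\Nm\fb)^{-1}\prod(1-1/\Nm\fp)$, the product being over the $\fp$ above these primes. Hence the residues add up to $\rho(a/q)YV(1)=\rho(a/q)I(\beta)$.

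On the line $s=1/2+it$, integration by parts in $V$ lets us discard $|t|>T=N^\delta(1+Y|\beta|)$. Note that $q_1T\ll N^\delta L$. Plancherel's theorem gives $\int|V(\frac12+it)|^2dt\ll1$. The hybrid mean value theorem \cite[Theorem 6.4]{Mon} gives
\[
\sum_{\chi\bmod q_1}\int_{-T}^T|P(\tfrac12+it,\chi)|^2dt\ll(q_1T+L)\sum_{\ell\in\mathcal L}\frac\ell{|\mathcal L|^2}\lsim N^\delta L.
\]
Also $\sum_\fb(\Nm\fb)^{-1/2}\lsim1$. We apply \eqref{eq:subconvex} and then Cauchy--Schwarz in $(\psi,\chi,t)$. As $\delta$ is arbitrary, the line contributes
\[
\lsim Y^{1/2}L^{1/2}L^{n(1/4-\kappa)}\ll NX^{1-2n\kappa}\le N/X.\qedhere
\]
\end{proof}

We can now transfer the absence of norm differences from $g$ to its lift.

\begin{cor}\label{cor:vanish}
Let $g$ be spread and supported on a set $A$ with $(A-A)\cap\mathcal N_K=\emptyset$, and let $f$ be its lift. Let $v$ be the norm of an integral ideal in $\fK^{-1}$. Let $G$ be a function on $(\Z/k\Z)^2$ with $|G|\le1$, where $vk\le X^{1/2}$. Then
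\[
\E_{x\in\Zh,\,u\in U_\fK}\,f(x)f(x+vu)G(x,x+vu)\lsim vk^2X^{-\eps^2/16}.
\]
\end{cor}

\begin{proof}
Sum Lemma \ref{lem:arcs} over a smooth dyadic partition of unity, and extend evenly to negative $d$. The large sieve and \eqref{eq:rho} show that $\sum_{|d|\le4N/X}|\fS(d)|\lsim N/X$. We obtain finitely supported functions $\nu$ and $E$ such that
\begin{equation}\label{eq:model}
\nu(d)=\fS(d)+E(d)\quad(|d|\le N),\qquad\|\widehat E\|_\infty\lsim N/X,
\end{equation}
and $\nu(d)=0$ unless $v|d|\in\mathcal N_K$.

Next we sieve. For $p\notin S$, let $\pi_p\ge2^{-n}$ be the probability that $Z_p$ is a unit. Put $R=X^{\eps/8}$ and
\[
\Lambda(d)=\sum_{j\le R}\ \prod_{p\mid j}\bigl(\pi_p^{-1}\one_{p\nmid d}-1\bigr),
\]
where $j$ is squarefree and prime to $S$. This polynomial has level $R$, and $\sum_\xi|\widehat\Lambda(\xi)|\lsim R$. Let $c(\xi)$ be the coefficients of $\Lambda\fS$, which has level $XR$, and put $c_0(\xi)=\E_{u\in U}\,e(\xi u)$. We claim that, for $q(\xi)\le N$,
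\begin{equation}\label{eq:c}
c(\xi)=c_0(\xi)\ \text{ if }q(\xi)\le R,\qquad|c(\xi)|+|c_0(\xi)|\lsim q(\xi)^{-1+\eps/2}.
\end{equation}
If $q(\xi)\le X/R$, then $c(\xi)=\E\,\Lambda(Z)e(-\xi Z)$, and by independence only the terms with $j\mid q(\xi)$ contribute. When $q(\xi)\le R$ all these terms are present, and their sum conditions $Z$ to be a unit at the primes dividing $q(\xi)$. This proves the equality. The bound follows from \eqref{eq:rho} for $c_0$, and for $c$ when $q(\xi)\le X/R$. When $q(\xi)>X/R$ we have $|c(\xi)|\lsim R^2/q(\xi)$ and $R^2\le q(\xi)^{\eps/2}$. This proves \eqref{eq:c}.

At the cost of a factor $k^2$, we may assume that $G(x,y)=e(\alpha x+\beta y)$ with $k\alpha,k\beta\in\Z$. Put $\gamma(x)=g(x)e(\alpha x)$ and $\gamma'(y)=g(y)e(\beta y)$. The hypothesis on $A$ gives
\[
v\sum_{x,d}\gamma(x)\gamma'(x+vd)\Lambda(d)\nu(d)=0.
\]
Inserting \eqref{eq:model} and applying Parseval's identity to the error, we get
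\begin{equation}\label{eq:complete}
\sum_{\xi\in\Q/\Z}c(v\xi)\,\widehat\gamma(\xi)\widehat{\gamma'}(-\xi)\lsim vR\,\frac NX\sum_xg(x)^2\le vRX^{-\eps}.
\end{equation}
The expectation in the statement is the same sum with $c_0$ in place of $c$, restricted to those $\xi$ for which $\xi-\alpha$ and $\xi+\beta$ have denominators at most $X$. Since $vRk\le X$, the terms with $q(v\xi)\le R$ are the same in both sums. Every other term in either sum has $R<q(\xi)\le X^2$, and its coefficient is $\lsim v\,q(\xi)^{-1+\eps/2}$. By Lemma \ref{lem:restriction}, these terms contribute $\lsim vR^{-\eps/2}=vX^{-\eps^2/16}$.
\end{proof}

Our last estimate concerns the ramified primes. For each $p\in S$, fix $\fp$ as in \eqref{eq:sym}, and let $\Gamma_p=\Nm_{K_\fp/\Q_p}(K_\fp^\times)$. By local class field theory this is an open subgroup of $\Q_p^\times$ of index at most $n$. Call $c\bmod M$ a \emph{norm class} if $c+M\Z_p\subset\Gamma_p$ for every $p\in S$. Call $I\subset\Z/M\Z$ \emph{independent} if $I-I$ contains no norm class.

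\begin{lem}\label{lem:ramified}
There is an integer $M=m_0^n$, whose prime factors are the primes of $S$, with the following property. Let $\sigma$ be a real signed measure on $\Z/M\Z$ such that
\begin{equation}\label{eq:frostman}
|\sigma|(a\bmod m^n)\le m^{1-\eps/2-n}\qquad\text{for all $a$ and all }m\mid m_0.
\end{equation}
Then $|\sigma(I)|\le1/2$ for every independent set $I$.
\end{lem}

\begin{proof}
Recall from \cite[Theorems 4 and 7]{Lov} that $\vartheta(\mathcal G)$ is the largest entry sum of a positive semidefinite matrix of trace $1$ that vanishes on the edges of the graph $\mathcal G$, and that $\vartheta$ is multiplicative under strong products. It clearly does not increase on passing to an induced subgraph.

Fix $p\in S$. Choose $b\ge1$ with $1+p^b\Z_p\subset\Gamma_p$, and let $B$ be a large multiple of $n!$, so that $p^B\in\Gamma_p$. Colour each pair $\{x,y\}$ in $V=[0,p^{B-b-n})\cap\Z$ by the coset $(x-y)\Gamma_p$. This is well defined because $-1\in\Gamma_p$. Let $\mathcal G_i$ be the graph of the pairs that do not have colour $i$. The diagonal of the strong product of the $\mathcal G_i$ has no edges, so $\prod_i\vartheta(\mathcal G_i)\ge|V|$. Thus $\vartheta(\mathcal G_i)\ge|V|^{1/n}$ for some $i$. Let $(z_{xy})$ be an optimal matrix for this graph. Choose an integer $a$, of valuation less than $n$, in the inverse of the $i$-th coset, and put
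\[
k(d)=\frac1{\vartheta(\mathcal G_i)}\sum_{a(x-y)\equiv d\ (p^B)}z_{xy}\qquad(d\in\Z/p^B\Z).
\]
Then $\sum_dk(d)=1$ and $\widehat k\ge0$. For $x\ne y$ the valuation of $a(x-y)$ is less than $B-b$. So every nonzero class in the support of $k$ lies in $\Gamma_p$, and
\[
w:=k(0)=\vartheta(\mathcal G_i)^{-1}\le p^{-(1-\eps/4)B/n}
\]
once $B$ is large. We fix one such $B$ for all $p\in S$.

For $J\ge1$, define $k_p$ on $\Z/p^{BJ}\Z$ by $k_p(0)=(p^Bw)^J$ and
\[
k_p(d)=p^{B(j+1)}w^j\,k(d/p^{Bj})\qquad\text{if }p^{Bj}\mid d,\quad p^{B(j+1)}\nmid d,\quad0\le j<J.
\]
This function has mean $1$. If $p^{Bj}<q(\xi)\le p^{B(j+1)}$, its normalized Fourier coefficient at $\xi$ is
\[
w^j\bigl(\widehat k(p^{Bj}\xi)-w\bigr)+w^{j+1}=w^j\,\widehat k(p^{Bj}\xi)\ge0.
\]
With $M=\prod_{p\in S}p^{BJ}$, keeping only the zero frequency gives
\[
\sigma(I)^2\le\sum_{x,y\in I}\sigma(x)\sigma(y)\prod_{p\in S}k_p(x-y).
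\]
For a pair $(x,y)$, let $j_p\le J$ be maximal with $p^{Bj_p}\mid x-y$, and put $m=\prod_pp^{Bj_p/n}$. The product of the kernels is $O(m^{n-1+\eps/4})$, uniformly in $J$. By \eqref{eq:frostman}, the pairs with a given $m$ contribute $O(m^{-\eps/4})$. Since $I$ is independent, a pair contributes only if some $j_p$ equals $J$. The sum of $m^{-\eps/4}$ over these $m$ tends to $0$ as $J\to\infty$, so it suffices to take $J$ large.
\end{proof}

\section{Concluding the proof of Theorem \ref{thm:main}}

Put $\lambda=1-(1-\eps)/n$, and suppose for a contradiction that $D_K(N)/N^\lambda$ is unbounded. Then there are arbitrarily large $N$ at which this ratio exceeds both $1$ and all its earlier values. For such an $N$, take an extremal set $A$ and put $g=\one_A/|A|$.

We check that $g$ is spread. The first condition in \eqref{eq:spread} says that $|A|\ge N^\lambda$, and it implies the second when $m>X$. Let $m\le X$. Since $m^n\mathcal N_K\subset\mathcal N_K$, a class modulo $m^n$ contains at most
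\[
D_K(\lceil N/m^n\rceil)\le2m^{-n\lambda}|A|=2m^{1-\eps-n}|A|
\]
elements of $A$. Summing over the classes inside a class modulo $d$ gives the second condition. Let $f$ be the lift of $g$.

\subsection{The positive functional}
Take $M$ from Lemma \ref{lem:ramified}, and set
\[
k_0=2M+2,\qquad r=k_0r_0,\qquad W=\{0,1\}^r,\qquad t=3^r,
\]
where $r_0$ is fixed with $2^{r_0}\ge(2n+6)/\eps$. A \emph{subcube} of $W$ is a product of nonempty subsets of $\{0,1\}$. For $C\subset W$, put $\varpi(C)=t^{|C|-1}$ if $C$ is a subcube, $\varpi(\emptyset)=1$, and $\varpi(C)=0$ otherwise.

Let $P_0$ be a large constant, to be chosen after all of these. For $p\notin S$, let $P_p=p^J$ be the least power of $p$ that is at least $P_0$, and put
\[
e_p=p^{n(J-1)+1},\qquad\mathcal D_p=\Bigl\{\sum_{0\le j<J}a_jp^{nj}:\ 0\le a_j<p\Bigr\}.
\]
Thus $|\mathcal D_p|=P_p\le e_p$ and $e_p\mid P_p^n$. The elements of $\mathcal D_p$ are distinct modulo $e_p$, and their differences have valuations divisible by $n$. For $p\ge P_0$ we simply have $P_p=e_p=p$.

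Choose $y\in\mathcal D_p^W$ with probability proportional to $\prod_{a\in\mathcal D_p}\varpi(y^{-1}(a))$. Independently choose uniform $c,z_\omega\in\Z_p$ and $u\in\Z_p^\times$. Let $\tau_p$ be the law of
\[
x_\omega=c+u(y_\omega+e_pz_\omega)\qquad(\omega\in W).
\]
If $P_0\ge|W|^2$, then at least half of all $y$ are injective, and these have weight $1$. Hence
\begin{equation}\label{eq:atom}
\text{each $y$ has probability at most }2(t/P_p)^{|W|}.
\end{equation}
For $p\in S$, let $\tau_p$ be Haar measure on $\Z_p^W$, and put $e_p=1$. The product $\tau=\prod_p\tau_p$ has uniform marginals. Each $\tau_p$ is invariant under simultaneous translations and under dilations by units.

Call $x\in\Zh^W$ \emph{good} if there is no $p\notin S$ for which $2^{r_0}$ of the $x_\omega$ agree modulo $e_p$. For real polynomials $h_\omega$ and $h$, define
\[
\T(h_\omega)=\int\prod_{\omega\in W}h_\omega(x_\omega)\,d\tau,\qquad\T^\circ(h_\omega)=\int_{\text{good}}\ \prod_{\omega\in W}h_\omega(x_\omega)\,d\tau,\qquad\|h\|=\T(h,\dots,h)^{1/|W|}.
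\]

\begin{lem}\label{lem:holder}
The function $\|\cdot\|$ is a seminorm, $\|h\|\ge|\E h|$, and
\begin{equation}\label{eq:holder}
|\T(h_\omega)|\le\prod_\omega\|h_\omega\|.
\end{equation}
If the $h_\omega$ have level $N$, then
\begin{equation}\label{eq:bounded}
|\T(h_\omega)|+|\T^\circ(h_\omega)|\lsim\prod_\omega\|h_\omega\|_*.
\end{equation}
\end{lem}

\begin{proof}
Split $W$ into two copies of $\{0,1\}^{r-1}$ along any coordinate. For nonempty $C$ and $C'$, the set $(C\times\{0\})\cup(C'\times\{1\})$ is a subcube exactly when $C=C'$ is one. So, for real numbers $v_C$,
\[
\sum_{C,C'}\varpi\bigl((C\times\{0\})\cup(C'\times\{1\})\bigr)v_Cv_{C'}=\Bigl(1-\frac{3^{r-1}}t\Bigr)v_\emptyset^2+\frac1t\sum_{C\text{ subcube}}\bigl(v_\emptyset+t^{|C|}v_C\bigr)^2\ge0.
\]
By the Schur product theorem, the weight of $y$ is a symmetric positive semidefinite kernel in the two halves of $y$. This property survives averaging over $c,u,z_\omega$ and taking products over primes. So $\tau$ defines a positive semidefinite form on functions of half of the variables. Applying Cauchy--Schwarz in each of the $r$ coordinates in turn, as for the Gowers norms, gives \eqref{eq:holder}. The triangle inequality follows by expanding $\|h+h'\|^{|W|}$. Taking all but one function equal to $1$ gives $\|h\|\ge|\E h|$.

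For \eqref{eq:bounded} we use the following inequality. If every variable occurs in at least two of the functions $\phi_\omega$, then
\begin{equation}\label{eq:twice}
\sum\prod_\omega|\phi_\omega|\le\prod_\omega\|\phi_\omega\|_{\ell^2},
\end{equation}
where each norm is taken over the variables of that function. This follows by summing one variable at a time, using Cauchy--Schwarz and $\ell^\infty\le\ell^2$.

Both measures are products over $p$, and both are invariant under translating a single $x_\omega$ by $\prod_pe_p\Z_p$. So we may delete every frequency whose denominator does not divide $\prod_pe_p$. We then fix the coordinates at the primes below $P_0$, which multiplies the $*$-norms by $O(1)$. Only squarefree denominators $q_\omega$, composed of unramified primes $p\ge P_0$, remain.

Consider the term with components $(h_\omega)_{q_\omega}$, and put $W_p=\{\omega:p\mid q_\omega\}$. Under either measure, the mass of a point $(x_\omega\bmod p)_{\omega\in W_p}$ depends only on which entries are equal. By \eqref{eq:atom} it is $O(p^{-|W_p|})$. It is therefore a linear combination, with coefficients $O(p^{-|W_p|})$, of the indicators that $x$ is constant on each block of a partition of $W_p$. A partition with a singleton block contributes nothing, because $(h_\omega)_{q_\omega}$ has mean zero in the coordinate $p$. There are $\lsim1$ choices of partitions at all the primes together. For each remaining choice, \eqref{eq:twice} bounds the contribution by
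\[
\lsim\prod_\omega q_\omega^{-1}\cdot q_\omega^{1/2}\|(h_\omega)_{q_\omega}\|_2.
\]
Moreover, the term vanishes if some prime divides exactly one $q_\omega$. So we may write $q_\omega=\prod_{C\ni\omega}k_C$, where $C$ runs over the subsets of $W$ with $|C|\ge2$. Applying \eqref{eq:twice} to the variables $k_C$, and then the divisor bound, proves \eqref{eq:bounded}.
\end{proof}

\subsection{The unramified primes}
A \emph{multiplier} is a function $\phi:\Z/M\Z\to[-1,1]$. By \eqref{eq:bounded} and Corollary \ref{cor:lift}, $\|\phi f^{m,a}\|\lsim m^{1-\eps}$. On the other hand $\|f\|\ge1$. Hence
\[
m^{-1+\eps/2}\,\|\phi f^{m,a}\|
\]
attains its maximum at a triple $(m_1,a_1,\phi_1)$ with $m_1\lsim1$. Put $F=f^{m_1,a_1}$ and $\Delta=\|\phi_1F\|$, so that $\Delta\ge1$. The function $\phi^{m,a}$ is again a multiplier, so maximality gives
\begin{equation}\label{eq:maximal}
\|(\phi F)^{m,a}\|\le m^{1-\eps/2}\Delta\qquad\text{for all }m,\ a,\ \phi.
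\end{equation}

\begin{lem}\label{lem:good}
If $P_0$ is large enough, then for all multipliers $\phi_\omega$,
\[
|\T^\circ(\phi_\omega F)-\T(\phi_\omega F)|\le\tfrac18M^{-k_0}\Delta^{|W|}.
\]
\end{lem}

\begin{proof}
Implied constants in this proof do not depend on $P_0$. Let $\mathcal P$ be a finite set of primes outside $S$, and let $\one_b$ be the indicator of a class $b$ modulo $\prod_{p\in\mathcal P}e_p$. We claim that
\begin{equation}\label{eq:class}
\|\one_b\,\phi F\|\le\Delta\prod_{p\in\mathcal P}2tP_p^{-\eps/2}.
\end{equation}
At $p\in\mathcal P$, all the $x_\omega$ lie in the class $b$ with probability at most $(P_p/e_p)\cdot2(t/P_p)^{|W|}\le(2t/P_p)^{|W|}$. Given this event, they are independent and uniform in that class. Put $m=\prod_{p\in\mathcal P}P_p$. The conditional law of the whole tuple is then that of $(a_\omega+m^nx'_\omega)_\omega$. Here $x'$ has law $\tau$, and the $a_\omega$ are independent, uniform in the class $b$ at the primes of $\mathcal P$, and zero at all other primes. Applying \eqref{eq:holder} and \eqref{eq:maximal} for each fixed $(a_\omega)$ proves \eqref{eq:class}.

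The indicator of goodness at $p$ is
\[
\prod_{C\subset W,\ |C|=2^{r_0}}\bigl(1-\one[\text{$x$ is constant modulo $e_p$ on $C$}]\bigr).
\]
Expand this product and merge overlapping sets. We get $1$ together with $O(1)$ signed terms. Each term says that $x$ is constant modulo $e_p$ on each of $j\ge1$ disjoint sets of size at least $2^{r_0}$. It is thus a sum of $e_p^j$ products of class indicators, each involving at least $j2^{r_0}$ vertices. Charge a factor $2tP_p^{-\eps/2}\le1$ for each such vertex. The total charge at $p$ is
\[
\ll\sum_{1\le j\le|W|}\bigl(P_p^{\,n-\eps2^{r_0}/2}\bigr)^j\ll P_p^{-3}.
\]
Now multiply these expansions over finitely many primes, estimate each term by \eqref{eq:holder} and \eqref{eq:class}, and let the set of primes grow. The difference in the lemma is at most
\[
\Bigl(\prod_{p\notin S}\bigl(1+O(P_p^{-3})\bigr)-1\Bigr)\Delta^{|W|}\ll P_0^{-2}\Delta^{|W|}.\qedhere
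\]
\end{proof}

We fix such a $P_0$ from now on.

\subsection{The ramified primes}
Divide the $r$ coordinates into $k_0$ blocks of size $r_0$, and let $\omega_i\in W$ be the indicator of the $i$-th block. A subcube containing two of the $\omega_i$ has more than $2^{r_0}$ elements. Hence, for almost every good $x$, the points $x_{\omega_i}$ are distinct modulo $e_p$ for all $p\notin S$.

For $\mathbf c\in(\Z/M\Z)^{k_0}$, place $\one_{c_i}\phi_1F$ at each $\omega_i$ and $\phi_1F$ at all other vertices. Let $\Pi(\mathbf c)$ and $\Pi^\circ(\mathbf c)$ be the resulting values of $\T$ and $\T^\circ$. Then
\begin{equation}\label{eq:total}
\sum_{\mathbf c}\Pi(\mathbf c)=\Delta^{|W|}.
\end{equation}
We show that the left side is at most half of the right side.

First let $I\subset\Z/M\Z$ be independent. By the Hahn--Banach theorem there is a signed measure $\sigma$ on $\Z/M\Z$ such that
\[
\sigma(I)=\|\one_I\phi_1F\|/\Delta,\qquad\Bigl|\int\phi\,d\sigma\Bigr|\le\|\phi\phi_1F\|/\Delta\quad\text{for all }\phi.
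\]
If $m\mid m_0$, then $\|\one_{a\bmod m^n}\,h\|=m^{-n}\|h^{m,a}\|$ for every $h$, because $\tau_p$ is Haar measure for $p\in S$. So \eqref{eq:maximal} implies \eqref{eq:frostman}, and Lemma \ref{lem:ramified} gives $\|\one_I\phi_1F\|\le\Delta/2$. The indicator of the condition $\{c_1,\dots,c_{k_0}\}=I$ is $\sum_{I'\subset I}(-1)^{|I\setminus I'|}\prod_i\one_{I'}(c_i)$, and subsets of independent sets are independent. By \eqref{eq:holder},
\begin{equation}\label{eq:independent}
\Bigl|\sum_{\{c_1,\dots,c_{k_0}\}\text{ independent}}\Pi(\mathbf c)\Bigr|\le4^M2^{-k_0}\Delta^{|W|}=\tfrac14\Delta^{|W|}.
\end{equation}

For every other $\mathbf c$, some $c=c_j-c_i$ with $i\ne j$ is a norm class. We claim that then
\begin{equation}\label{eq:dependent}
\Pi^\circ(\mathbf c)=o(1)\qquad(N\to\infty).
\end{equation}
Put $T=X^{\eps^2/(128|W|)}$. At all vertices except $\omega_i$ and $\omega_j$, replace $F$ by $(f_{\le T})^{m_1,a_1}$. Since $m_1\lsim1$, \eqref{eq:bounded} and Corollary \ref{cor:lift} show that the error is $\lsim T^{-\eps/2}$. Expand the functions at these vertices into characters. The absolute values of the resulting coefficients sum to $O(T^{2|W|})$.

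Fix one product of characters, and take its conditional expectation given $(x_{\omega_i},x_{\omega_j})$, under $\tau$ restricted to the good tuples. This factors over the primes. The factor at $p$ is $1$ unless $p$ divides one of the denominators, and in any case it depends only on the pair modulo $e_p$. So the conditional expectation is bounded by $1$ and has period $O(T^{|W|})$.

Next we identify the law of the pair. The point $x_{\omega_i}$ is uniform and independent of $d=x_{\omega_j}-x_{\omega_i}$. Outside $S$, the law of $d$ is a mixture of laws of $s^n$ times a uniform unit, where $s$ divides the product of the $P_p$ with $p<P_0$. At $S$ it is Haar measure, and the multipliers confine $d$ to the class $c$.

As $c$ is a norm class, for each $p\in S$ the coordinate $d_p$ is the norm of an integer of $K_\fp$, whose valuation $i_p$ depends only on $c$. Put
\[
\fa=s\prod_{p\in S}\fp^{i_p},\qquad v=\Nm\fa=O(1),\qquad\fK=[\fa]^{-1}.
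\]
If $\fc\in\fK$ is prime to $S$, then $\fa\fc$ has a totally positive generator $\alpha$. At the primes of $S$, both $d$ and $\Nm\alpha=v\Nm\fc$ are norms of local generators of $\fa$. It follows that $d\in vU_\fK$. Thus, for each $s$, the measure of $d$ on the class $c$ is a bounded multiple of the law of $vu$, with $u$ uniform on $U_\fK$, restricted to that class.

Finally, substitute $F(x)=f(a_1+m_1^nx)$. Each term becomes $O(m_1^n)$ times an expectation of the kind in Corollary \ref{cor:vanish}, for the ideal $m_1\fa$ and a modulus $k\ll m_1^nT^{|W|}$. Therefore
\[
\Pi^\circ(\mathbf c)\lsim T^{-\eps/2}+T^{4|W|}X^{-\eps^2/16}=T^{-\eps/2}+X^{-\eps^2/32},
\]
which proves \eqref{eq:dependent}.

There are at most $M^{k_0}$ such tuples $\mathbf c$. Combining \eqref{eq:total}, \eqref{eq:independent}, \eqref{eq:dependent} and Lemma \ref{lem:good}, we obtain
\[
\Delta^{|W|}\le\bigl(\tfrac14+\tfrac18\bigr)\Delta^{|W|}+o(1).
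\]
Since $\Delta\ge1$, this is false for large $N$. Hence $D_K(N)\ll N^{1-(1-\eps)/n}$. Together with the construction in the introduction, this proves Theorem \ref{thm:main}. \hfill\qedsymbol

\section{The even-degree examples of Theorem \ref{thm:even}}\label{sec:even}

When $-1$ is not a local norm, digit strings can be ranked so that adding a norm never lowers the rank. Ranks at different primes can then be added, and one extra condition serves all the primes at once. This use of ordered digits is in the spirit of Krachun's construction for squares \cite{Kra}.

Let $c_0=1+\sum_{p\ge3}((p-1)\log p)^{-1}$, which is finite. Choose a finite set $\mathcal P$ of odd primes such that
\[
s:=\sum_{p\in\mathcal P}\frac1{p-1}\ge\frac{c_0}\delta.
\]
Let $n$ be any common multiple of the numbers $p-1$, and put $f_p=n/(p-1)$. By Krasner's lemma and weak approximation, there is a field $K$ of degree $n$ with the following two properties. For each $p\in\mathcal P$, the algebra $K\otimes\Q_p$ is the unramified extension of $\Q_p(\zeta_p)$ of degree $f_p$. Some prime outside $\mathcal P$ is inert in $K$. The norm group of $\Q_p(\zeta_p)$ is $p^\Z(1+p\Z_p)$, so
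\begin{equation}\label{eq:cyclotomic}
\Nm\alpha\in p^{f_p\Z}(1+p\Z_p)\qquad(\alpha\in K^\times,\ p\in\mathcal P).
\end{equation}

Given $N$, put $Y=N^{1/(ns)}$, $J_p=\lfloor\log Y/\log p\rfloor$ and $Q=\prod_{p\in\mathcal P}p^{f_pJ_p}$. Then $N\ll_KQ\le N$. For an integer $0\le x<Q$, let $x_{p,j}$ be its base-$p$ digit in position $f_pj$. Let $B$ be the set of those $x$ with $x_{p,j}\le p-2$ for all $p\in\mathcal P$ and $0\le j<J_p$. By the Chinese remainder theorem,
\[
|B|=Q\prod_{p\in\mathcal P}(1-1/p)^{J_p}\ge QY^{1-c_0}.
\]
Define
\[
R_p(x)=\sum_{0\le j<J_p}x_{p,j}\,p^{J_p-1-j},\qquad R(x)=\sum_{p\in\mathcal P}R_p(x).
\]

Suppose that $x,y\in B$ and $y-x=\Nm\alpha\ne0$. If $x\equiv y\pmod{p^{f_pJ_p}}$, then $R_p(y)=R_p(x)$. Otherwise, by \eqref{eq:cyclotomic}, the lowest digit in which $x$ and $y$ differ is in a position $f_pj$ with $j<J_p$, and $y_{p,j}\equiv x_{p,j}+1\pmod p$. As $x_{p,j}\le p-2$, this is an equality of integers, so $R_p(y)>R_p(x)$. The second case occurs for some $p$, because $x\not\equiv y\pmod Q$. Hence $R(y)>R(x)$.

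So no level set of $R$ in $B$ has a difference in $\mathcal N_K$. Since $R$ takes $O(Y)$ values, one of these sets has size
\[
\gg QY^{-c_0}\gg N^{1-c_0/(ns)}\ge N^{1-\delta/n}.
\]
Translating it by $1$ gives a subset of $[N]$, and Theorem \ref{thm:even} follows. \hfill\qedsymbol

\end{document}
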